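\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\A{{\mathbb A}}
\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\kb{{\bar k}}
\def\gm{{\mathfrak m}}
\def\eps{{\varepsilon}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Conic bundles over a finite field]
{$R$-equivalence and weak approximation on conic bundles over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an arbitrary finite field. We show that $R$-equivalence is trivial on every conic bundle surface over $\PP^1_k$. More generally, every smooth $k$-variety obtained by iterating Severi--Brauer and quadric fibrations satisfies weak approximation over $k(t)$ away from one place.
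\end{abstract}

\maketitle

\section{Main result}

Let $k$ be a finite field with $q=p^\nu$ elements, $K=k(t)$ the function field of the projective line over $k$. This paper concerns rational curves, defined over $k$, through prescribed points of a smooth projective separably rationally connected $k$-variety $X$. Koll\'ar and Szab\'o \cite[Theorem 7]{KS} proved that any two $k$-points of $X$ are $R$-equivalent, that is, joined by a chain of such curves, once $q$ exceeds a bound depending on the degree and dimension of $X$. They asked whether the bound can be dropped (\cite[Question 11]{KS}, see also \cite[Suggestion 10.2]{CT}). They also asked whether every morphism to $X$ from a finite subscheme of a smooth curve $C$ extends to $C$ \cite[Question 12]{KS}. Theorem \ref{th:main} answers the first question affirmatively for all conic bundle surfaces, and for all iterated Severi--Brauer and quadric fibrations. For the same varieties it answers the second question when $C=\A^1$.

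Earlier results allowing many degenerate fibres require either a large field, as in \cite{KS} and in Mestre's construction of rational multisections (see \cite[\S1]{Bo}), or a special configuration of these fibres. Boughattas \cite[Theorem 1.8]{Bo} proved that $R$-equivalence on a conic bundle surface is trivial if $q$ is odd and the non-split fibres lie over rational points and one further point, whose degree is 2 or odd. He posed the general case as a question, and deduced it from the conjecture that the Brauer--Manin obstruction controls weak approximation over $K$ \cite[Question 1.9, Corollary 5.3]{Bo}. Like Mestre and Boughattas, we remove the ramification of a Brauer class by a change of variable on the line. The new point is that the ramification locus can first be moved to an almost arbitrary position, by permutation polynomials which create no further ramification.

\bigskip

We write $k_r$ for the extension of $k$ of degree $r$ in $\kb$. The {\it degree} of $z\in\kb$ is $[k(z):k]$. It is a multiple of the degree of $g(z)$ for every $g\in k[t]$, a fact we use without comment.

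A {\it conic bundle surface} is a smooth projective surface with a morphism to $\PP^1_k$ whose fibres are conics, the generic one being smooth. We call a smooth geometrically integral $k$-variety $X$ an {\it iterated fibration} if there is a chain $k=F_0\subset\dots\subset F_j=k(X)$ in which each $F_i$ is the function field of a Severi--Brauer variety, or of a smooth projective quadric of positive dimension, over $F_{i-1}$. Conic bundles over rational varieties are examples.

Let $Z$ be a Severi--Brauer variety of dimension $m-1$ over $K$, or a smooth projective quadric of positive dimension, in which case we put $m=2$. We recall three classical facts.
\begin{itemize}
\item[(a)] $Z(K_v)\neq\emptyset$ for almost all places $v$ of $K$.
\item[(b)] $Z$ has a point over every extension of $K_v$ of degree divisible by $m$. (This is local class field theory; a quadric contains a smooth conic.)
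\item[(c)] If $Z(K_v)\ne\emptyset$ for all $v$, then $Z$ has a $K$-point. It is then $K$-rational and satisfies weak approximation.
\end{itemize}

\begin{theorem}\label{th:main}
Let $k$ be a finite field and $X$ an iterated fibration over $k$.

{\rm (i)} The set $X(K)$ is nonempty, and it is dense in $\prod_{v\in S}X(K_v)$ for every finite set $S$ of places of $K$ not containing $\infty$.

{\rm (ii)} If $X$ is proper and $T\subset\A^1_k$ is a finite subscheme, then every $k$-morphism $T\to X$ extends to $\PP^1_k\to X$. In particular, $R$-equivalence is trivial on $X(k)$.

{\rm (iii)} If $X$ is a conic bundle surface, $C$ is any smooth projective geometrically integral $k$-curve, and $T\subset C$ is a finite reduced subscheme, then every $k$-morphism $T\to X$ extends to $C\to X$.
\end{theorem}

\begin{remark}
For smooth proper families with separably rationally connected special fibre over a Henselian discrete valuation ring, specialization is bijective on $R$-equivalence classes \cite{Ko}. Hence $R$-equivalence is also trivial on a smooth projective surface over a local field which has good reduction to a conic bundle surface, whatever the size of the residue field. We do not prove approximation at the remaining place $\infty$ in (i), and we do not settle the questions of \cite{KS} for arbitrary separably rationally connected varieties.
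\end{remark}

The theorem will be derived from a statement about polynomials. It takes over the role which Schinzel's hypothesis plays in the method of Colliot-Th\'el\`ene and Sansuc \cite{CTS}.

\begin{prop}\label{prop:key}
Let $n\ge1$, and let $f,g_0,\gm\in k[t]$ with $\gm\ne0$. Suppose that $f(g_0)$ is prime to $\gm$ and that $f$ does not vanish on all of $k$. Then there is a polynomial $g\equiv g_0\pmod{\gm}$, of positive degree divisible by $n$, such that every irreducible factor of $f(g)$ has degree divisible by $n$.
\end{prop}

\begin{remark}
When $q$ is large in terms of $\deg f$, Pollack \cite{Po} obtained by substitutions the analogue of Schinzel's hypothesis itself for the irreducible factors of $f$. In Proposition \ref{prop:key} there is no relation between $q$ and the degrees of $f$ and $\gm$.
\end{remark}

To construct $g$ we use a group of permutations of $\kb$. Fix $n$, and let $\Pi$ be the set of primes dividing $2np\nu(q-1)$. Let $a\in k^*$ be a nonsquare if $p$ is odd, and let $a=1$ if $p=2$. Put
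$$
D(\xi)=\xi+a/\xi,\qquad U=\prod_{\ell\notin\Pi}\Z_\ell^*\subset\widehat{\Z}^*.
$$
The group $U$ acts on $\kb^*$ by $\xi\mapsto\xi^u$ and fixes $k^*$. It therefore acts on $\kb$ by $u\cdot D(\xi)=D(\xi^u)$. Next, make $\kb$ a $k[\tau]$-module by $\tau z=z^q$. By the normal basis theorem, $k_r$ is free of rank one over $R_r=k[\tau]/(\tau^r-1)$. The group $V=\varprojlim R_r^*$ acts on $\kb$ and maps onto each $R_r^*$.

Let $G$ be the group of permutations of $\kb$ generated by $U$, $V$ and the translations by elements of $k$. It contains $\tau$ and commutes with it. So it preserves degrees and permutes the closed points of $\A^1_k$.

\begin{prop}\label{prop:group}
For every large $r$ there is a $G$-orbit $O_r$, consisting of elements of degree $r$, with the following properties.

{\rm (i)} The number of elements of degree $r$ outside $O_r$ is at most $q^{o(r)}$.

{\rm (ii)} Let $\Omega_r$ be the set of closed points corresponding to $O_r$. If $r_1<\dots<r_j$ are multiples of $p$ and $r_1$ is large enough in terms of $q$ and $n$, then the group induced by $G$ on $\Omega_{r_1}\cup\dots\cup\Omega_{r_j}$ contains $\Alt(\Omega_{r_1})\times\dots\times\Alt(\Omega_{r_j})$.
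\end{prop}

This is reminiscent of Carlitz's theorem on generators of the symmetric group of a finite field \cite{Ca}, but here all coefficients are confined to the fixed subfield $k$. The proof of (ii) uses the list of doubly transitive groups, and hence the classification of finite simple groups.

\begin{proof}[Proof of Theorem \ref{th:main} from Proposition \ref{prop:key}]
For a nonconstant $g\in k[t]$, let $g^*\colon K\to K$ be the $k$-embedding $t\mapsto g$. If the map $g\colon\PP^1\to\PP^1$ sends a place $w$ to $v$, then $g^*$ extends to an embedding $K_v\to K_w$. We first show:

\smallskip
$(*)$ {\it Let $Z$ be as in {\rm (a)--(c)}, and let $\gm\ne0$ be a multiple of $t$ such that $Z(K_v)\ne\emptyset$ for all $v\mid\gm$. Then the base change $g^*Z$ is $K$-rational for some nonconstant $g\equiv t\pmod\gm$.}
\smallskip

Let $f$ be the product of the monic irreducible polynomials at which $Z$ has no local point. Then $f$ is prime to $\gm$, and in particular $f(0)\ne0$. Apply Proposition \ref{prop:key} with $g_0=t$ and $n=m\cdot(\deg f)!$. Let $w$ be a place and $v$ its image under $g$. If $v$ is finite and $v\nmid f$, then $Z(K_v)\ne\emptyset$. If $v\mid f$, then $w\mid f(g)$, so the residue degree of $K_w/K_v$ is divisible by $m$. If $v=\infty$, then $[K_w:K_v]=\deg g$ is divisible by $m$. Thus $g^*Z$ has a $K_w$-point in every case, and $(*)$ follows from (c).

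(i) By the implicit function theorem the assertion depends only on $k(X)$. Arguing by induction on the length of the chain, we may assume that there is a smooth projective morphism $\pi\colon X\to Y$, whose fibres are Severi--Brauer varieties or quadrics, and that (i) holds for $Y$.

Each $X(K_v)$ is nonempty. Indeed, $Y(K)\ne\emptyset$, so by (b) the variety $X$ has a point over a totally ramified extension of $K_v$, and such an extension is isomorphic to $K_v$ as a $k$-algebra. We may therefore assume that $S$ contains the place $t=0$.

Let $\mathcal U_v\subset X(K_v)$, $v\in S$, be nonempty open sets. The sets $\pi(\mathcal U_v)$ are open, so some $y\in Y(K)$ lies in all of them. Let $Z$ be the fibre over $y$, and choose $x_v\in Z(K_v)\cap\mathcal U_v$. Apply $(*)$, taking for $\gm$ a high power of the product of the primes in $S$. For $v\in S$, the embedding $g^*$ extends to an endomorphism of $K_v$ which is congruent to the identity modulo $\gm$ on the valuation ring. Hence $g^*(x_v)\in\mathcal U_v$ if the power is high enough. Since $\pi$ is defined over $k$, the points $g^*(x_v)$ lie on the fibre over $g^*(y)\in Y(K)$, which is $g^*Z$. This fibre is rational, so it has a $K$-point belonging to every $\mathcal U_v$.

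(ii) By smoothness, $T\to X$ lifts to the completed local rings at the points of $T$, and the lifts form open subsets of the sets $X(K_v)$. By (i), some $K$-point lies in all these subsets. It extends to $\PP^1_k$ by properness. For the last assertion take $T=\{0,1\}$.

(iii) Let $S\subset\PP^1(\kb)$ be a finite Galois-stable set containing $0$, $\infty$ and the image of $T$. By the Chinese remainder theorem there is $\phi\in k[t]$ of even degree such that $\phi(t)-z$ has a zero of order exactly 2 at each finite $z\in S$. Let $Z$ be the generic conic. By (b), $\phi^*Z$ has local points at the places in $S$. By $(*)$ we obtain a polynomial $\phi\circ g$ which fixes $S$ pointwise, has even ramification index at each point of $S$, and is such that the pull-back $X'$ of $X$ along it is a $k$-rational surface.

The fibres of $X'$ and $X$ over $S$ coincide, so the given morphism lifts to $T\to X'$. Consider a point of $T$ with residue field $\kappa$, and its image $x'\in X'(\kappa)$. We claim that a section of $X'\to\PP^1$ over $\kappa[[s]]$ passes through $x'$, where $s$ is a local parameter on the base. If the fibre is smooth at $x'$, this is Hensel's lemma. Otherwise $x'$ is a node of the fibre, because double lines are excluded by Tsen's theorem over $\kb$. Then $X'$ is formally given by
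$$
Q(x,y)+\text{higher terms}=s^{2j}c(s),\qquad c(0)\ne0,
$$
with $Q$ a nondegenerate binary quadratic form. Since $Q$ represents $c(0)$ over $\kappa$, Hensel's lemma gives a solution with $x,y\in s^j\kappa[[s]]$, as claimed.

Thus at each point of $T$ the smooth locus of $X'$ has a point over the completion of $k(C)$ with the prescribed reduction. This locus is rational, so it satisfies weak approximation over $k(C)$. We get a morphism $C\to X'\to X$ with the required restriction to $T$.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}

In this section we assume Proposition \ref{prop:group}. Let $n'$ be the prime-to-$p$ part of $n$. Call a polynomial in $k[t]$ {\it $N$-regular} if it permutes $k_N$ and its derivative has no zero in $k_N$. This property is stable under composition, and it is preserved when $N$ is replaced by a divisor.

\begin{lemma}\label{lem:real}
Let $\gamma\in G$ and $N\ge1$. There is an $N$-regular polynomial $P$ which agrees with $\gamma$ on $k_N$ and is such that every $z\notin k_N$ with $P(z)\in k_N$ has degree divisible by $n'$.
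\end{lemma}

\begin{proof}
The conclusion is stable under composition and is obvious for translations. It remains to treat $V$ and $U$.

1. Let $\gamma\in V$. The cyclotomic function field over $k(\tau)$ of modulus $\tau^N-1$ has Galois group $R_N^*$, has constant field $k$, and is unramified at $\tau=0$ \cite[Ch.~12]{Ro}. It is therefore linearly disjoint from $k(\mu_{n'})(\tau^{1/n'})$. Apply Chebotarev's theorem to the automorphism of the compositum given by $\gamma$ and a generator of the Kummer group $\mu_{n'}$. We obtain an irreducible $h\in k[\tau]$, with $h(0)\ne0$, which has the same image as $\gamma$ in $R_N$ and is such that the order of $\tau$ modulo $h$ is divisible by $n'$.

Write $h=\sum h_i\tau^i$ and put $P=\sum h_it^{q^i}$. Then $P'=h(0)$, and $P$ agrees with $\gamma$ on $k_N$. If $P(z)\in k_N$, then $z=z_0+w$ with $z_0\in k_N$ and $P(w)=0$. As $P$ permutes every $k_d$ with $d\mid N$, we have $z_0\in k(P(z))$, whence $w\in k(z)$. If $w\ne0$, its annihilator is $(h)$, so its degree is the order of $\tau$ modulo $h$.

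2. Let $\gamma=u\in U$, and put $e=4n\nu$. Let $F$ be the cyclotomic field of level $e(q^{2N}-1)$ over $\Q$. Then $u$ defines an automorphism of $F$ which is trivial on $\mu_e$. The Galois group of $F(p^{1/e})/F$ has index at most 2 in $\mu_e$, because $p^{1/d}$ lies in no abelian extension of $\Q$ for $d>2$. So $u$ has a lift multiplying $p^{1/e}$ by a root of unity of order divisible by $e/2$. By Chebotarev's theorem there is a prime $\ell\ne p$ such that $\ell\equiv u\pmod{q^{2N}-1}$ and the order of $p$ modulo $\ell$ is divisible by $2n\nu$. The order of $q$ modulo $\ell$ is then divisible by $2n$.

Let $P$ be the Dickson polynomial defined by $P(D(\xi))=\xi^\ell+(a/\xi)^\ell=D(\xi^\ell)$. It agrees with $u$ on $D(k_{2N}^*)\supset k_N$. We have
$$
P'(D(\xi))=\ell\,(a/\xi)^{\ell-1}\sum_{i=0}^{\ell-1}(\xi^2/a)^i,
$$
which does not vanish for $\xi\in k_{2N}^*$, since $\ell\nmid p(q^{2N}-1)$. Suppose $z=D(\xi)$ and $P(z)\in k_N$, so that $\xi^\ell\in k_{2N}^*$. If $\xi\in k_{2N}^*$, then $u\cdot z=P(z)$ and $z\in k_N$. Otherwise $\ell$ divides the order of $\xi$. Then $2n$ divides the degree of $\xi$, and $n$ divides the degree of $z$.
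\end{proof}

The next lemma provides the positions to which the roots of $f$ will be moved.

\begin{lemma}\label{lem:target}
For every $N$ there are an $N$-regular polynomial $\psi_0$ of degree divisible by $n$ and a number $\delta>0$ with the following property. If $\Sigma$ is the set of $y\in\kb$ such that all roots of $\psi_0(t)-y$ have degree divisible by $n$, then $|\Sigma\cap O_r|\ge\delta q^r$ for all large $r$.
\end{lemma}

\begin{proof}
Put $J=(t^{q^N}-t)^2$. Let $\ell$ be a large prime, and choose $e$ with $N<e\le N+n$ so that $n$ divides $d=1+e+\ell$. Let $h_1$ be monic irreducible of degree $e$. By the prime number theorem for progressions \cite[Ch.~4]{Ro}, there is a monic irreducible $h_2$ of degree $\ell$ with $h_1h_2\equiv1\pmod J$. Then $\psi_0=th_1h_2$ is congruent to $t$ modulo $J$, so it is $N$-regular.

The Galois group of $\psi_0(t)-y$ over $k(y)$ is transitive. Specializing at $y=0$, we see that it contains an element of cycle type $(1,e,\ell)$, hence an $\ell$-cycle. Since $d/2<\ell\le d-3$, the group is primitive, and it contains $A_d$ by Jordan's theorem \cite[Theorem 3.3E]{DM}. So does the Galois group over $\kb(y)$, which is a normal subgroup with cyclic quotient. The cycle types $(d)$ and $(n,d-n)$ have opposite parities, so each coset of $A_d$ contains a permutation all of whose cycle lengths are divisible by $n$. By Chebotarev's theorem \cite[\S6.4]{FJ}, for some $\delta>0$ and all large $r$ the set $\Sigma$ contains at least $2\delta q^r$ elements of degree $r$. It remains to use Proposition \ref{prop:group}(i).
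\end{proof}

\begin{lemma}\label{lem:core}
Let $n\mid N$, and let $f\in k[t]$ have no root in $k_N$. There is an $N$-regular polynomial $\psi$ of degree divisible by $n$ such that all roots of $f\circ\psi$ have degree divisible by $n$.
\end{lemma}

\begin{proof}
Take $\psi_0$, $\delta$, $\Sigma$ from Lemma \ref{lem:target}. If $f$ is constant, take $\psi=\psi_0$. Otherwise we proceed in three steps. We are free to replace $f$ by $f\circ\phi$ for any $N$-regular $\phi$.

1. {\it We may assume that all roots of $f$ have degree divisible by $pn/n'$.} Let $h\in k[\tau]$ be the product of the monic irreducible polynomials which divide the annihilator of some root of $f$ but do not divide $\tau^N-1$. The additive polynomial $\phi$ corresponding to $h^n$ is $N$-regular. Let $\phi(z)=\alpha$ with $f(\alpha)=0$, and let $r$ be the degree of $z$.

If an irreducible factor of $h$ divides the annihilator of $\alpha$, then its $(n+1)$st power divides the annihilator of $z$, and hence divides $\tau^r-1$. So the $p$-part of $r$ exceeds $n$. If there is no such factor, then $\alpha\in k_{Np^j}\setminus k_N$ for some $j$, so the $p$-part of the degree of $\alpha$ exceeds that of $N$. In both cases $pn/n'$ divides $r$.

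2. {\it We may assume in addition that every root of $f$ lies in some $O_r$, with $r$ as large as we wish, and that $O_r$ contains at most $\delta q^r$ roots.} Let $b=\deg f$, and let $r_0\ge N$ be large. Let $J_1$ be the product of $J=(t^{q^N}-t)^2$ and of the monic irreducible polynomials of degree at most $r_0$ which do not divide $J$. Put $w=\deg J_1$. Choose $\phi_0$ of degree less than $w$ with $\phi_0\equiv t\pmod J$ and $\phi_0\equiv0\pmod{J_1/J}$. Consider $\phi=\phi_0+J_1\phi_1$, where $\phi_1$ is a uniformly random monic polynomial of degree $w$.

Every such $\phi$ is $N$-regular and maps all elements of degree at most $r_0$ into $k_N$. Hence the degree $r$ of a root of $f\circ\phi$ satisfies $r_0<r\le2bw$. If $z$ is a fixed element whose degree $r$ is in this range, then $\phi(z)$ is uniformly distributed on a set of $q^{\min(r,w)}\ge q^{r/(2b)}$ elements. So $z$ is a root of $f\circ\phi$ with probability at most $bq^{-r/(2b)}$. By Proposition \ref{prop:group}(i) and Markov's inequality, the probability that $f\circ\phi$ violates one of the required conditions is at most
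$$
\sum_{r>r_0}\bigl(q^{o(r)}+\delta^{-1}\bigr)\,b\,q^{-r/(2b)}.
$$
This is less than 1 for large $r_0$.

3. Let $B$ be the set of roots of $f$. By steps 1 and 2 and Proposition \ref{prop:group}(ii), there is $\gamma\in G$ with $\gamma^{-1}(B)\subset\Sigma$. Choose a multiple $N_1$ of $N$ with $B\subset k_{N_1}$, and let $P$ be the polynomial given by Lemma \ref{lem:real} for $\gamma$ and $N_1$. Put $\psi=P\circ\psi_0$. Let $z$ be a root of $f\circ\psi$ and $y=\psi_0(z)$, so that $P(y)\in B$. If $y\in k_{N_1}$, then $y\in\gamma^{-1}(B)\subset\Sigma$, and $n$ divides the degree of $z$. Otherwise $n'$ divides the degree of $y$. Together with step 1, this gives the same conclusion.
\end{proof}

We return to the data of Proposition \ref{prop:key}. Choose a multiple $N$ of $n$ and an exponent $e\ge1$ such that $\gm$ divides $\gm_1=(t^{q^N}-t)^e$. Choose $c\in k$ with $f(c)\ne0$. Let $g_1$ be a nonconstant polynomial congruent to $g_0$ modulo $\gm$, and to $c$ modulo the primes dividing $\gm_1$ but not $\gm$. Then $f\circ g_1$ has no root in $k_N$. Let $\psi$ be given by Lemma \ref{lem:core} for this polynomial.

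Since $\psi$ is $N$-regular, a polynomial $h$ is divisible by $\gm_1$ if and only if $h\circ\psi$ is. Thus $t\mapsto\psi$ induces an automorphism of the finite ring $k[t]/(\gm_1)$, and some iterate $\psi^{\circ j}$, $j\ge1$, is congruent to $t$ modulo $\gm_1$. Put $g=g_1\circ\psi^{\circ j}$. Then $g\equiv g_0\pmod\gm$ and $n\mid\deg g$. If $f(g(z))=0$, then $\psi^{\circ(j-1)}(z)$ is a root of $f\circ g_1\circ\psi$, so $n$ divides the degree of $z$. \qed

\section{Proof of Proposition \ref{prop:group}}

Throughout this section $q$ and $n$ are fixed and $r$ is large. We write $A\lesssim B$ for $A\le q^{o(r)}B$, and $A\approx B$ for $A\lesssim B\lesssim A$.

Put $L=q^{2r}-1$. By the divisor bounds in $\Z$ and $k[\tau]$, both $L$ and $\tau^r-1$ have at most $q^{o(r)}$ divisors, and hence $o(r)$ distinct prime factors. The $\Pi$-part of $L$ is $O(r)$. A $U$-orbit in $k_{2r}^*$, for the action by powers, has the form $\zeta H^\circ$. Here the order of $\zeta$ involves only primes in $\Pi$, the subgroup $H$ has order prime to $\Pi$, and $H^\circ$ is the set of generators of $H$. In particular $|H|$ is odd, and $|H^\circ|\approx|H|$. A $V$-orbit in $k_r$ is the set of generators of a submodule $M$, and its size is $\approx|M|$. Since $k_r\subset D(k_{2r}^*)$, we conclude that
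\begin{equation}\label{eq:few}
\text{each of $U$ and $V$ has at most $q^{o(r)}$ orbits on $k_r$.}
\end{equation}

Call $x\in k_r$ {\it large} if $|Ux|\ge q^{4r/5}$. A large element has degree $r$, because $Ux\subset k(x)$. By \eqref{eq:few}, the number of elements of $k_r$ which are not large is $\lesssim q^{4r/5}$. Finally, note that $D^{-1}(k_r)=T^+\cup T^-$, where
$$
T^+=\{\xi:\xi^{q^r-1}=1\},\qquad T^-=\{\xi:\xi^{q^r+1}=a\}.
$$

\medskip

(i) We show that the large elements lie in one $G$-orbit, and that all other orbits of elements of degree $r$ are very small.

\begin{lemma}\label{lem:weil}
If $x,x'\in k_r$ are large, then $Ux+1$ meets $Ux'$.
\end{lemma}

\begin{proof}
Let $E\subset\mathbb G_m^2$ be the curve $D(\xi')=D(\xi)+1$. It is the fibre product of two separable double covers of the line. Their branch loci, $\{\pm2\sqrt a\}$ and $\{\pm2\sqrt a-1\}$, are disjoint by the choice of $a$. So $E$ is smooth and geometrically irreducible. Its smooth completion has genus one and four points at infinity, at which $(\ord\xi,\ord\xi')=(\pm1,\pm1)$.

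For every prime $\ell\ne p$, the functions $\xi,\xi'$ are independent modulo $\ell$th powers in $\kb(E)^*$. For odd $\ell$ this is seen from the orders at infinity. For $\ell=2$ we must also exclude that $\xi\xi'$ is a square; a square root would be a function of degree one on a curve of genus one.

Consider cosets $\zeta H\subset T^{\pm}$ and $\zeta'H'\subset T^{\pm}$ of finite subgroups, the two signs being independent. Let $e=(q^r\mp1)/|H|$ and $e'=(q^r\mp1)/|H'|$. By Kummer theory, the preimage of $E$ under $(y,y')\mapsto(\zeta y^e,\zeta'y'^{e'})$ is geometrically irreducible. It is a tame \'etale cover of $E$, so its genus and its number of points at infinity are $O(ee')$. It is stable under $(y,y')\mapsto(y^{\pm q^r},y'^{\pm q^r})$, which is the Frobenius of a $k_r$-form of $\mathbb G_m^2$. By Weil's theorem this Frobenius has $q^r+O(ee'q^{r/2})$ fixed points on it. Dividing by $ee'$, we get
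$$
|E\cap(\zeta H\times\zeta'H')|=|H||H'|q^{-r}+O(q^{r/2}).
$$
Now write $Ux=D(\zeta H^\circ)$ and $Ux'=D(\zeta'H'^\circ)$. By M\"obius inversion over subgroups, the number of points of $E$ in $\zeta H^\circ\times\zeta'H'^\circ$ is at least $q^{3r/5}-q^{r/2+o(r)}>0$.
\end{proof}

Let $O_r$ be the $G$-orbit containing the large elements of $k_r$. In the next proof, the construction of a subfield from quotients of differences is the device used in the sum-product theorem of Bourgain, Katz and Tao \cite{BKT}.

\begin{lemma}\label{lem:growth}
Fix $\eps>0$. For large $r$, every $G$-orbit $O$ of elements of degree $r$ with $|O|\ge q^{\eps r}$ equals $O_r$.
\end{lemma}

\begin{proof}
We shall prove the following claim: {\it if $x\in O$ and $|Ux|\gtrsim|O|$, then $x^2$ lies in a field $F$ with $k\subset F\subset k_r$ and $|F|\approx|O|$.}

This suffices. By \eqref{eq:few}, at least two thirds of the elements of $O$ satisfy the hypothesis of the claim. As $O+1=O$, it holds for both $x$ and $x+1$ for some $x$. The two fields obtained have orders $\approx|O|$ of the form $q^{r/j}$ with $j\le2/\eps$, so they coincide. A finite field containing $x^2$ and $(x+1)^2$ contains $x$. Hence $F=k_r$ and $|O|\approx q^r$, so $O$ contains a large element.

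1. Write $Ux=D(\Xi)$ with $\Xi=\zeta H^\circ$, so that $|H|\approx|O|$. Each element of $O$ generates a submodule of size $\lesssim|O|$. By \eqref{eq:few}, there are a submodule $M$ and a subset $A\subset\Xi$ with $D(A)\subset M$ and $|A|\approx|M|\approx|O|$. Fix a generator $h$ of $H$, and write the elements of $A$ as $\zeta h^i$. Shrinking $A$ by a factor of at most 2 for each prime $\ell$ dividing $|H|$, we may assume that for each such $\ell$ the residues of these exponents lie either all in $\{1,\dots,(\ell-1)/2\}$ or all in its negative.

For $\alpha=\zeta h^i$ and $\beta=\zeta h^j$ in $A$, put $\xi=\zeta h^{(i+j)/2}$ and $\eta=h^{(i-j)/2}$, the exponents being taken modulo $|H|$. Then $\xi\in\Xi$, the pair $(\xi,\eta)$ determines $(\alpha,\beta)$, and
\begin{equation}\label{eq:product}
(\eta+\eta^{-1})D(\xi)=D(\alpha)+D(\beta)\in M.
\end{equation}
These pairs are the edges of a bipartite graph between $\Xi$ and $H$, with $\approx|O|^2$ edges. By the Cauchy--Schwarz inequality, there are $\xi_1\in\Xi$ and $A'\subset\Xi$, with $|A'|\approx|O|$, such that each $\xi\in A'$ has $\gtrsim|O|$ neighbours in common with $\xi_1$. By \eqref{eq:product},
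\begin{equation}\label{eq:ratio}
|M\cap\lambda M|\gtrsim|M|\quad\text{for }\lambda=D(\xi)/D(\xi_1),\ \xi\in A'.
\end{equation}

2. For $\lambda\in k_r$ put $\|\lambda\|=\dim_k(M+\lambda M)/M$. Then $\|\lambda\pm\mu\|$ and $\|\lambda\mu\|$ are at most $\|\lambda\|+\|\mu\|$, and $\|\lambda^{-1}\|=\|\lambda\|$ for $\lambda\ne0$. Choose $\rho=o(r)$ bounding $\|\lambda\|$ for all $\lambda$ in \eqref{eq:ratio}, and put $\Lambda_j=\{\lambda:\|\lambda\|\le j\rho\}$. We have $|\Lambda_1|\gtrsim|O|$. Every nonzero element of $\Lambda_{10}$ is a quotient of two elements of $M$ in at least $|M|q^{-10\rho}-1$ ways, so $|\Lambda_{10}|\lesssim|O|$. As $|O|\ge q^{\eps r}$, it follows that $|\Lambda_{10}|<|\Lambda_1|^2$.

Let $\lambda\in\Lambda_8$. The map $\Lambda_1\times\Lambda_1\to\Lambda_{10}$, $(b,c)\mapsto b+\lambda c$, is not injective. Hence $\lambda=(b-b')/(c'-c)$ with $b,b',c,c'\in\Lambda_1$, and $\lambda\in\Lambda_4$. Thus $F=\Lambda_4=\Lambda_8$ is a field containing $k$, and $|F|\approx|O|$.

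3. Let $\sigma$ be the $|F|$th power map. The ratios in \eqref{eq:ratio} lie in $F$, so there is $c\ne0$ with $D(\xi^\sigma)=cD(\xi)$ for all $\xi\in A'$. Since $|A'|^2/|H|$ tends to infinity, there is $\eta\in H\setminus\{1\}$ such that $\xi,\xi\eta\in A'$ for at least five values of $\xi$. Put $\theta=\eta^\sigma$; then $\theta^2\ne1$. For these $\xi$, the relations at $\xi$ and $\xi\eta$ give
\begin{align*}
(\theta-\theta^{-1})\,\xi^\sigma&=c\bigl((\eta-\theta^{-1})\xi+(\eta^{-1}-\theta^{-1})a/\xi\bigr),\\
(\theta-\theta^{-1})\,a/\xi^\sigma&=c\bigl((\theta-\eta)\xi+(\theta-\eta^{-1})a/\xi\bigr).
\end{align*}
Their product is a polynomial equation of degree at most four in $\xi$ with five roots. Its coefficient $c^2(\eta-\theta^{-1})(\theta-\eta)$ must therefore vanish.

If $\theta=\eta$, the two relations read $\xi^\sigma=c\xi$ and $a/\xi^\sigma=ca/\xi$. If $\theta=\eta^{-1}$, they read $\xi^\sigma=ca/\xi$ and $a/\xi^\sigma=c\xi$. In both cases $c^2=1$ and $\xi^\sigma\in\{\pm\xi,\pm a/\xi\}$. The last condition is $U$-invariant, so it holds throughout $\Xi$. Therefore $x^\sigma=\pm x$, which proves the claim.
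\end{proof}

By Lemma \ref{lem:growth} and \eqref{eq:few}, for every $\eps>0$ the number of elements of degree $r$ outside $O_r$ is $\lesssim q^{\eps r}$. This proves (i).

\medskip

(ii) From now on $p\mid r$. For $x\in k_r$, put $\chi(x)=\pm1$ if $D^{-1}(x)$ consists of two elements of $T^{\pm}$, and put $\chi(x)=0$ at the branch points of $D$. If $p$ is odd, $\chi(x)$ is the quadratic character of $x^2-4a$ in $k_r$. If $p=2$, then $\chi(x)=(-1)^{\Tr_{k_r/\F_2}(1/x)}$ for $x\ne0$. Each sign is taken by $(\frac12+o(1))q^r$ large elements.

Write $U=U^+\times U^-$, where $U^+$ is the product of the factors $\Z_\ell^*$ with $\ell\mid q^r-1$. Since $\gcd(q^r-1,q^r+1)$ divides 2, the group $U^+$ fixes the elements of sign $-1$, and $U^-$ fixes those of sign $+1$.

\begin{lemma}\label{lem:two}
The group $G$ is doubly transitive on $\Omega_r$.
\end{lemma}

\begin{proof}
1. Let $(x,y)$ and $(x',y')$ be two pairs, each consisting of large elements of opposite signs. Their $U$-orbits are $Ux\times Uy$ and $Ux'\times Uy'$. By Lemma \ref{lem:weil}, the translate of the first set by $(1,1)$ meets the second. So all such pairs lie in a single $G$-orbit $\mathcal P\subset O_r\times O_r$.

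For $x,y\in O_r$, write $x\sim y$ if $(x,y)\notin\mathcal P$. This relation is symmetric and $G$-invariant, and it holds when $x$ and $y$ are conjugate over $k$. It is also transitive. Indeed, let $d(x,y)$ be the proportion of the permutations $\gamma$ induced by $G$ on $O_r$ for which $\chi(\gamma x)\ne\chi(\gamma y)$. If $x\sim y$, this inequality forces $\gamma x$ or $\gamma y$ not to be large, so $d(x,y)=o(1)$. If $(x,y)\in\mathcal P$, then $d(x,y)\ge\frac12-o(1)$. Transitivity now follows from the triangle inequality for $d$.

It remains to show that $x\sim y$ only if $x$ and $y$ are conjugate.

2. {\it If $x\sim y$ and $|Vx|\ge q^{9r/10}$, then $\Tr x=\Tr y$, where $\Tr=\Tr_{k_r/k}$.}

Since $p\mid r$, the element $\Tr\in R_r$ has square zero, so $1+\Tr$ is a unit. Hence
$$
x+\Tr x\sim y+\Tr y\sim x+\Tr y,
$$
and $x\sim x+c$ for $c=\Tr y-\Tr x$. Suppose $c\ne0$. Let $V_1\subset R_r^*$ be the subgroup of units congruent to 1 modulo $\tau-1$; its index is $q-1$. For $h\in V_1$ we have $hx\sim hx+c$. Both elements are large for all but a proportion $o(1)$ of these $h$. Therefore
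\begin{equation}\label{eq:sum}
\sum_{h\in V_1}\chi(hx)\chi(hx+c)=(1-o(1))|V_1|\approx q^r.
\end{equation}

On the other hand, Weil's bound gives $\sum_{z\in k_r}\chi(z)\chi(z+c)\omega(z)=O(q^{r/2})$ for every additive character $\omega$. It applies because $(z^2-4a)((z+c)^2-4a)$ is squarefree for odd $p$, while for $p=2$ the function $1/z+1/(z+c)+bz$ has a simple pole for every $b$. Thus the sum of $\chi(z)\chi(z+c)$ over any affine $k$-subspace of $k_r$ is $O(q^{r/2})$. By inclusion--exclusion over the prime factors of $\tau^r-1$, the indicator function of $V_1$ is a signed sum of at most $q^{o(r)}$ indicator functions of affine subspaces of $R_r$. The kernel of the linear map $h\mapsto hx$ on $R_r$ has at most $q^{r/10}$ elements. So the sum in \eqref{eq:sum} is $\lesssim q^{3r/5}$, a contradiction.

3. Let $W$ be the product of the $\Pi$-part of $L$ and of the primes $\ell\le8r$, $\ell\notin\Pi$, which divide $L$. For each $d\mid2r$, at most $\min(8r/d,\,d\log_2q)$ of these primes have the property that $q$ has order $d$ modulo $\ell$. Hence there are at most $r^{1/2+o(1)}$ of them in all, and $W\le q^{o(r)}$. Note that $a^W=1$.

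{\it If $x=D(\xi)$, $|Ux|\ge q^{19r/20}$ and $x\sim y$, then some conjugate of $y$ equals $D(\theta\xi)$ with $\theta^W=1$.}

Write $y=D(\eta)$. It is enough to prove that $\xi^W=\eta^{\pm Wq^i}$ for some $i$. Suppose not, and consider
$$
s_j=\Tr D(\xi^{1+Wj})-\Tr D(\eta^{1+Wj}),\qquad j\in\Z/L\Z.
$$
This is a sum of $4r$ geometric progressions with nonzero coefficients and with ratios $\xi^{\pm Wq^i}$, $\eta^{\pm Wq^i}$, $0\le i<r$. The ratio $\xi^W$ occurs only once. Otherwise $\xi^W+\xi^{-W}$ would lie in a proper subfield of $k_r$, and the order of $\xi$ would be $\lesssim q^{r/2}$. By Vandermonde's determinant, $s_j$ does not vanish for $4r$ consecutive values of $j$.

The primes dividing $L$ but not $W$ exceed $8r$. The proportion of $j$ for which all of $1+Wj,\dots,1+W(j+4r-1)$ are prime to $L$ is the product of $1-4r/\ell$ over these primes, which is $\gtrsim1$. Hence for a proportion $\gtrsim1$ of all $j$, the exponent $1+Wj$ is the residue modulo $L$ of some $u\in U$, and $s_j\ne0$. This yields $\gtrsim q^{19r/20}$ distinct elements $u\cdot x$ with $\Tr(u\cdot x)\ne\Tr(u\cdot y)$. By \eqref{eq:few}, one of them has a $V$-orbit of size at least $q^{9r/10}$. As $u\cdot x\sim u\cdot y$, this contradicts step 2.

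4. Suppose that some $x\in O_r$ is equivalent to an element $y$ not conjugate to it. By transitivity of $G$, the same is true of every $x\in O_r$. For $(1-o(1))q^r$ of these $x$, step 3 applies to both $x=D(\xi)$ and $x+1=D(\xi')$. Replacing $y$ by a conjugate, we have $y=D(\theta\xi)$ with $\theta\ne1$. Since $x+1\sim y+1$, the point $(\xi,\xi')\in E$ satisfies an equation
\begin{equation}\label{eq:last}
(D(\theta\xi)+1)^{q^i}=D(\theta'\xi')^{q^j},
\end{equation}
where $\theta^W=\theta'^W=1$, $\theta\ne1$, $0\le i,j\le r/2$ and $ij=0$.

None of these equations holds identically on $E$. If $i\ne j$, the two sides have different degrees, $4q^i$ and $4q^j$. If $i=j=0$, the Laurent polynomial $D(\theta\xi)+1-D(\theta'\xi')$ would be a multiple of $D(\xi)+1-D(\xi')$. The two have the same Newton polygon and the same constant term, so this would force $\theta=1$. Hence each equation \eqref{eq:last} has $O(q^{r/2})$ solutions on $E$. There are at most $(r+1)W^2\le q^{o(r)}$ equations, so they cannot account for $(1-o(1))q^r$ values of $x$.
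\end{proof}

\begin{lemma}\label{lem:cfsg}
Let $\Gamma$ be a doubly transitive group of sufficiently large degree $d$ which does not contain $A_d$. If $\gamma\in\Gamma$ fixes at least $2d/5$ points, then $\gamma$ has order at most $7$.
\end{lemma}

\begin{proof}
Assume $\gamma\ne1$. We go through the infinite families in the classification \cite[\S7.7]{DM}.

If $\Gamma$ is affine, the fixed points of $\gamma$ form an affine subspace over the prime field. It must be a hyperplane over $\F_2$, and then $\gamma^2=1$.

Suppose $\Gamma$ is a group of collineations of a projective space over $\F_Q$. A nonlinear collineation fixes at most $2\sqrt d$ points, and a nontrivial linear one at most $d/Q+1$. Hence $Q=2$ and $\gamma$ fixes a hyperplane pointwise, so again $\gamma^2=1$.

In the unitary, Suzuki and Ree families, a nontrivial element fixes $O(\sqrt d)$ points.

Finally, let $\Gamma=\mathrm{Sp}_{2j}(2)$ act on the $d=2^{j-1}(2^j\pm1)$ quadratic forms of one type. The $2^{2j}$ forms of both types make up an affine space, in which the forms fixed by $\gamma$ have codimension $\operatorname{rank}(\gamma-1)$. Since $2d/5>2^{2j-3}$, this rank is at most 2. The minimal polynomial of $\gamma$ over $\F_2$ then has degree at most 3, so the order of $\gamma$ is at most 7.
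\end{proof}

The group induced by $U^+$ on $\Omega_r$ is abelian and has $o(r)$ generators. It has an orbit of length at least $q^{4r/5}/r$, so one of the generators has order greater than 7. This element fixes all closed points of sign $-1$, which make up more than $2/5$ of $\Omega_r$. By Lemmas \ref{lem:two} and \ref{lem:cfsg}, the group induced by $G$ on $\Omega_r$ contains $\Alt(\Omega_r)$.

Since $|\Omega_r|=(1+o(1))q^r/r$, the sets $\Omega_{r_1},\dots,\Omega_{r_j}$ have distinct cardinalities. The commutator subgroup of $G$ maps into $\prod_i\Alt(\Omega_{r_i})$ and onto each factor. The factors are pairwise nonisomorphic simple groups, so by Goursat's lemma it maps onto the product. This establishes Proposition \ref{prop:group}, and with it Proposition \ref{prop:key} and Theorem \ref{th:main}. \qed

\begin{thebibliography}{BKT}

\bibitem[Bo]{Bo} E.~Boughattas, {\it Unirationality and $R$-equivalence for conic bundles over quasi-finite fields}, arXiv:2410.19686.

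\bibitem[BKT]{BKT} J.~Bourgain, N.~Katz and T.~Tao, {\it A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. {\bf 14} (2004), 27--57.

\bibitem[Ca]{Ca} L.~Carlitz, {\it Permutations in a finite field}, Proc. Amer. Math. Soc. {\bf 4} (1953), 538.

\bibitem[CT]{CT} J.-L.~Colliot-Th\'el\`ene, {\it Vari\'et\'es presque rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences}, arXiv:0809.1386.

\bibitem[CTS]{CTS} J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, {\it Sur le principe de Hasse et l'approximation faible, et sur une hypoth\`ese de Schinzel}, Acta Arith. {\bf 41} (1982), 33--53.

\bibitem[DM]{DM} J.~D.~Dixon and B.~Mortimer, {\it Permutation Groups}, Graduate Texts in Math. {\bf 163}, Springer, 1996.

\bibitem[FJ]{FJ} M.~D.~Fried and M.~Jarden, {\it Field Arithmetic}, 3rd ed., Springer, 2008.

\bibitem[Ko]{Ko} J.~Koll\'ar, {\it Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. {\bf 40} (2004), 689--708.

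\bibitem[KS]{KS} J.~Koll\'ar and E.~Szab\'o, {\it Rationally connected varieties over finite fields}, Duke Math. J. {\bf 120} (2003), 251--267; numbering as in arXiv:math/0203220.

\bibitem[Po]{Po} P.~Pollack, {\it An explicit approach to Hypothesis H for polynomials over a finite field}, in: Anatomy of Integers, CRM Proc. Lecture Notes {\bf 46}, Amer. Math. Soc., 2008, 259--273.

\bibitem[Ro]{Ro} M.~Rosen, {\it Number Theory in Function Fields}, Graduate Texts in Math. {\bf 210}, Springer, 2002.

\end{thebibliography}

\end{document}
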